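\documentclass[reqno,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage{enumerate,url}
\usepackage{hyperref}
\usepackage[left=2.5cm, right=2.5cm, bottom=3cm]{geometry}

\newcommand{\de}{\mathrel{\mathop:}=}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\mm}{\mathrm{m}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

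\begin{document}

\title{Unconditional primality testing in nearly cubic time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Without assuming any unproved hypothesis, we show that the primality of an integer $n$ can be decided deterministically in $O\left((\log n)^{3.149}\right)$ bit operations. The best unconditional exponent in the literature is $4+o(1)$. More generally, we obtain the exponent $3+\beta/2+\varepsilon$ for every $\beta\in(0,3/10]$ such that $x^{1-o(1)}$ primes $r\leq x$ have $x^{\beta}$-smooth $r-1$. By a recent preprint of OpenAI, every $\beta>0$ has this property. The running time then becomes $O\left((\log n)^{3+\varepsilon}\right)$, a bound previously known only under the Generalized Riemann Hypothesis.
\end{abstract}

\maketitle
\thispagestyle{empty}

\section{Introduction}

\subsection{Introduction to Frobenius congruences}
Let $n>1$ be an integer and put $L=\log n$. Let $K$ be an abelian number field whose conductor is coprime to $n$, and let $\sigma_n$ be the automorphism of $K$ induced by raising roots of unity to the $n$th power. If $n$ is prime, then
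\begin{equation}
\label{eq:Frobenius}
\alpha^{n}\equiv\sigma_n(\alpha) \pmod{n}
\end{equation}
for all $\alpha\in K$ that are integral at $n$. Many primality tests rest on a partial converse to this fact, for example:
\begin{enumerate}
\item Fermat's test and its refinements, where $K=\Q$.
\item The test of Adleman, Pomerance and Rumely~\cite{APR}, where $\alpha$ is a Gauss sum.
\item The tests of Agrawal, Kayal and Saxena~\cite{AKS} and of Lenstra and Pomerance~\cite{LP}, where $\alpha$ is a translate of a root of unity or of a Gaussian period.
\end{enumerate}
In a field of degree $d$, one instance of~\eqref{eq:Frobenius} takes about $dL^2$ bit operations to check. A fast test therefore needs a short list of instances, in fields of small degree, which no composite number satisfies.

\subsection{On the running time of primality tests}
In 1976, Miller~\cite{Miller} gave a deterministic test with running time $L^{4+o(1)}$ whose correctness depends on the Generalized Riemann Hypothesis (GRH). The test in~\cite{APR} is unconditional, but takes time $L^{O(\log\log L)}$. Polynomial time was first reached in~\cite{AKS}, and the exponent was lowered to $6+o(1)$ in~\cite{LP}. If random choices are allowed, then a proof of primality can be found in expected time $L^{4+o(1)}$, as was shown by Bernstein~\cite{Bernstein} following an idea of Berrizbeitia~\cite{Berrizbeitia}. Methods that use elliptic curves have conjectural running times $L^{4+o(1)}$ and $L^{3+o(1)}$, see~\cite{Morain} and~\cite{Mihailescu}, respectively.

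There have been two recent advances. Shunia~\cite{Shunia}, using an analytic theorem of OpenAI, obtained a deterministic test with running time $L^{4+o(1)}$ without GRH. Qin and Sun~\cite{QinSun} showed that under GRH one can achieve $L^{3+o(1)}$. They combine a short Miller test with Frobenius tests in cyclic CM fields.

In this paper we go below the exponent $4$ unconditionally. Like the algorithm in~\cite{QinSun}, ours has two parts, the second of which checks~\eqref{eq:Frobenius} in cyclic CM fields. Without GRH we can neither rely on a short Miller test nor prescribe the degrees of the fields. We deal with this as follows.

The first part is the Gauss sum test from~\cite{APR}, in the form due to Lenstra~\cite{LenstraBourbaki}, with its final search for divisors left out. A pigeonhole argument shows that an integer which passes it has a prime factor $p$ with $\log p\geq L^{0.501}$.

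The second part checks~\eqref{eq:Frobenius} for norms of Jacobi sums. As in~\cite{AKS}, we study a group modulo $p$ on which both $p$ and $n$ act through Galois automorphisms, and as in~\cite{KP}, we bound its size from below by counting smooth numbers. These smooth numbers never have to be computed, because Stickelberger's theorem implies that one fixed power of each of them is a product of Jacobi sums. For the upper bound we replace the binomial $p^{a}n^{b}-p^{a'}n^{b'}$ from~\cite{AKS} by the value at $(p,n)$ of an auxiliary polynomial that serves many fields at once. Then only the \emph{sum} of the degrees has to be large, and this can be arranged with small conductors.

The results are stated in Section~\ref{sec:Main}. The lower bound is proved in Section~\ref{sec:Jacobi}, see Proposition~\ref{prop:Lower}, and the upper bound in Section~\ref{sec:Auxiliary}, see Proposition~\ref{prop:Upper}. Section~\ref{sec:Computing} explains how the congruences are checked. In Section~\ref{sec:Primes} we choose the auxiliary primes and carry out the first part of the test. Everything is put together in Section~\ref{sec:Proofs}.

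\subsection{Notation}
The letters $p$, $q$, $r$ and $\ell$ denote primes. We write $P^{+}(m)$ for the largest prime factor of $m$, with $P^{+}(1)=1$, and $\omega(m)$ for the number of its distinct prime factors. The order of $m$ modulo $r$ is $\ord_r(m)$, the $t$th cyclotomic polynomial is $\Phi_t$, and $\zeta_r\de\exp(2\pi\mathrm{i}/r)$. The letter $e$ always denotes an even positive integer. We call a prime $r$ \emph{$e$-regular} if $(r-1)/e$ is a squarefree integer coprime to $e$. Note that this integer is then odd.

For a nonzero $F\in\Z[x,y]$, let $\|F\|$ be the sum of the absolute values of its coefficients, and let $\mm(F)$ be its logarithmic Mahler measure. Then $\mm(FG)=\mm(F)+\mm(G)$ and
\begin{equation}
\label{eq:Mahler}
0\leq \mm(F)\leq\log\|F\|\leq \mm(F)+\left(\deg_x F+\deg_y F\right)\log 2,
\end{equation}
see~\cite[Section~1.6]{BG}.

Time is measured in bit operations, and $\Ot$ suppresses logarithmic factors. We use the standard quasi-linear algorithms for multiplication, division, greatest common divisors, multipoint evaluation and interpolation, see~\cite{GG}. Real parameters in the algorithm are needed only approximately, and we ignore their rounding.

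\section{The main results}
\label{sec:Main}

The running time depends on what is known about primes $r$ for which $r-1$ is smooth. We begin with the two cases of most interest.

\subsection{Results from known estimates for shifted primes}
The only deep input to our first result is a theorem of Baker and Harman~\cite{BH}.

\begin{corollary}
\label{cor:BH}
There is a deterministic algorithm that decides whether $n$ is prime in time $O\left((\log n)^{3.149}\right)$.
\end{corollary}

The second result uses instead~\cite[Theorem~1.2]{OpenAI}. That paper is a preprint, and we quote its theorem without reproving it.

\begin{corollary}
\label{cor:Cubic}
For every $\varepsilon>0$ there is a deterministic algorithm that decides whether $n$ is prime in time $O_{\varepsilon}\left((\log n)^{3+\varepsilon}\right)$.
\end{corollary}

\subsection{The general estimate}
We say that $\beta>0$ is \emph{admissible} if
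\begin{equation}
\label{eq:Admissible}
\#\left\{r\leq x\colon P^{+}(r-1)\leq x^{\beta}\right\}=x^{1-o(1)} \quad\text{as}\quad x\to\infty.
\end{equation}

\begin{theorem}
\label{thm:Main}
Let $\beta\in(0,3/10]$ be admissible and let $\varepsilon>0$. Then there is a deterministic algorithm that decides whether $n$ is prime in time
\[
O_{\beta,\varepsilon}\left((\log n)^{3+\beta/2+\varepsilon}\right).
\]
\end{theorem}

\begin{remark}
Admissibility is used only to bound the running time. The answer of the algorithm is correct regardless of~\eqref{eq:Admissible}. We make no claim that the algorithm is practical.
\end{remark}

\begin{remark}
By~\cite[Theorem~1.1]{Lichtman}, every $\beta>15/(32\exp(1/2))=0.2843\ldots$ is admissible. This lowers the exponent in Corollary~\ref{cor:BH} to $3.143$.
\end{remark}

\section{Connection between Jacobi sums and the prime factors of $n$}
\label{sec:Jacobi}

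Here we show that Frobenius congruences for Jacobi sums force a certain greatest common divisor to be large. Throughout this section, $r\nmid n$ is an $e$-regular prime and $t$ is a divisor of $\ord_r(n^e)$. Thus $t$ divides $(r-1)/e$, and is odd and squarefree.

Let $K$ be the subfield of $\Q(\zeta_r)$ of degree $d\de et$, and let $\Delta\de\Gal(K/\Q)$. Write $\sigma_a$ for the automorphism $\zeta_r\mapsto\zeta_r^{a}$ and for its restriction to $K$. The degree $c\de(r-1)/d$ of $\Q(\zeta_r)$ over $K$ is odd, so complex conjugation $\iota\in\Delta$ is nontrivial. Since $c$ is coprime to $d$, the element $\vartheta\de\sigma_n^{e}$ has order $t$ in $\Delta$. It therefore generates the subgroup of $e$th powers.

For a prime $q\equiv1\pmod{r}$, put $s\de(q-1)/r$ and choose $g\in\F_q^{*}$ of order $r$. Let $\mathfrak{Q}$ be the prime ideal $(q,\zeta_r-g)$, and let $\mathfrak{q}$ be the prime of $K$ below it. Define a character $\chi$ of $\F_q^{*}$ by $\chi(z)=\zeta_r^{i}$ if $z^{s}=g^{i}$, and set
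\[
J_q\de\sum_{z\in\F_q\setminus\{0,1\}}\chi(z)\chi(1-z), \qquad \xi_q\de\Nm_{\Q(\zeta_r)/K}\left(J_q/\overline{J_q}\right).
\]
Recall that $J_q\overline{J_q}=q$, see~\cite[Chapter~8]{IR}. Hence $\xi_q$ is a unit away from $q$, and all its conjugates have modulus $1$. Finally, for $\rho\in\Delta$ let
\[
w(\rho)\de\#\left\{0<a<r/2\colon \sigma_a|_K=\rho\right\}-\#\left\{r/2<a<r\colon \sigma_a|_K=\rho\right\}.
\]
This function is \emph{odd}, meaning that $w(\iota\rho)=-w(\rho)$, and it does not depend on $q$. The next lemma is a form of Stickelberger's theorem. We include the proof because its first formula is also used for computation.

\begin{lemma}
\label{lem:Stickelberger}
For $0<a<r$ we have
\begin{equation}
\label{eq:Binomial}
\sigma_a(J_q)\equiv-\binom{as}{(r-a)s}\pmod{\mathfrak{Q}}.
\end{equation}
Moreover, $v_{\mathfrak{q}}(\rho\xi_q)=w(\rho)$ and $|w(\rho)|\leq\sqrt{r}\log r$ for all $\rho\in\Delta$. The translates of $w$ generate a subgroup of finite index $D\leq r^{d/2}$ in the group of odd functions $\Delta\to\Z$.
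\end{lemma}

\begin{proof}
Modulo $\mathfrak{Q}$, the number $\sigma_a(J_q)$ is the sum of $z^{as}(1-z)^{as}$ over $\F_q$. This polynomial has no constant term and has degree less than $2(q-1)$, so the sum is minus its coefficient of $z^{q-1}$. As $s$ is even, this gives~\eqref{eq:Binomial}. The binomial coefficient is prime to $q$ if $a>r/2$. Since $\sigma_a(J_q)\sigma_{-a}(J_q)=q$, the valuation of $\sigma_a(J_q)$ at $\mathfrak{Q}$ is $1$ for $a<r/2$ and $0$ for $a>r/2$. Taking norms gives $v_{\mathfrak{q}}(\rho\xi_q)=w(\rho)$.

The Fourier coefficients of $w$ at even characters vanish. For an odd character $\psi$ of $\Delta$, regarded as a Dirichlet character modulo $r$, we have the classical identity
\[
\sum_{\rho\in\Delta}w(\rho)\psi(\rho)=2\sum_{0<a<r/2}\psi(a)=\frac{2\left(\overline{\psi}(2)-2\right)}{r}\sum_{0<a<r}a\psi(a).
\]
Fourier inversion and the P\'olya--Vinogradov inequality give the bound on $|w(\rho)|$. The right-hand side is a nonzero multiple of $L(1,\overline{\psi})$, see~\cite[Theorem~4.9]{Washington}, so it does not vanish. The translates of $w$ therefore span all complex odd functions. An odd function is determined by its values on $d/2$ representatives for $\Delta/\langle\iota\rangle$, and up to sign there are $d/2$ translates. Thus $D$ is the modulus of a nonzero determinant of size $d/2$ whose rows have length at most $r$.
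\end{proof}

\begin{proposition}
\label{prop:Lower}
Let $\cQ$ be a set of $H$ primes $q\leq Q$ such that $q\equiv1\pmod{r}$, $q\nmid n$ and
\begin{equation}
\label{eq:Test}
\xi_q^{\,n}\equiv\sigma_n(\xi_q)\pmod{n}.
\end{equation}
Let $p$ be a prime factor of $n$ with
\begin{equation}
\label{eq:Liouville}
\log p>2^{\omega(t)}H\log Q+\log 2.
\end{equation}
Then there is an integer $j\geq0$ such that
\[
\log\gcd\left(\Phi_t(n^{e}),\,p^{e}-n^{ej}\right)\geq\frac{H\varphi(t)\log 2-3d^{2}\log r}{e}.
\]
\end{proposition}

\begin{proof}
We write the action of $\Z[\Delta]$ exponentially. Let $\Gamma\subset K^{*}$ be generated by all conjugates of the numbers $\xi_q$, $q\in\cQ$, and put
\[
\Psi\de\prod_{\ell\mid t}\left(1-\vartheta^{t/\ell}\right)\in\Z[\Delta].
\]
Among the $t$th roots of unity, the polynomial $\prod_{\ell\mid t}(1-x^{t/\ell})$ vanishes exactly at the imprimitive ones. Hence $\Phi_t(\vartheta)\Psi=0$, and the elements $\vartheta^{i}\Psi$, $0\leq i<\varphi(t)$, are linearly independent. They stay independent after multiplication by $1-\iota$, because $\iota\notin\langle\vartheta\rangle$. Let $\cG$ be the image of $\Gamma^{\Psi}$ in $(\cO_K/p)^{*}$.

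We first show that $\cG$ is large. Every ideal class of $K$ contains an integral ideal of norm at most $r^{d/2}$, so the class number satisfies $h\leq r^{d}\zeta_K(2)\leq(2r)^{d}$. For each subset $I$ of $\cQ\times\{0,\ldots,\varphi(t)-1\}$ put
\[
\mathfrak{a}_I\de\prod_{(q,i)\in I}\vartheta^{i}\mathfrak{q}.
\]
At least $2^{H\varphi(t)}/h$ of these ideals lie in one class. We keep only the corresponding sets $I$, fix one of them, say $I_0$, and write
\[
\mathfrak{a}_I\mathfrak{a}_{I_0}^{-1}=(a_I), \qquad u_I\de a_I^{(1-\iota)\Psi}.
\]
By the independence noted above, the numbers $u_I$ generate distinct ideals.

We claim that they are also distinct modulo $p$. Let $u=u_I/u_{I'}$ with $I\neq I'$. All conjugates of $u$ have modulus $1$, and $(u)=\overline{\mathfrak{d}}\mathfrak{d}^{-1}$, where $\mathfrak{d}$ is the denominator of $u$. The absolute values of the valuations of $u$ add up to at most $2^{\omega(t)+1}H\varphi(t)$, so
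\[
\log\Nm\mathfrak{d}\leq2^{\omega(t)}H\varphi(t)\log Q.
\]
If $u\equiv1\pmod{p}$, then $p$ divides the nonzero integral ideal $(u-1)\mathfrak{d}$. This gives $p^{d}\leq2^{d}\Nm\mathfrak{d}$, contrary to~\eqref{eq:Liouville}. The claim follows.

For each $q\in\cQ$, the function $\rho\mapsto v_{\mathfrak{q}}\left(\rho a_I^{1-\iota}\right)$ is odd. By Lemma~\ref{lem:Stickelberger}, some element of $\Gamma$ generates the same ideal as $a_I^{(1-\iota)D}$. It is important here that $D$ is the same for all $q$. The quotient of the two numbers is a unit whose conjugates all have modulus $1$. It is thus a root of unity, and its order divides $2r$. Consequently,
\[
u_I^{2rD}\in\Gamma^{\Psi}.
\]
As $p\neq r$, the group $(\cO_K/p)^{*}$ is a product of at most $d$ cyclic groups. Raising to the power $2rD$ is therefore at most $(2rD)^{d}$-to-one on it, and we obtain
\begin{equation}
\label{eq:GLarge}
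|\cG|\geq\frac{2^{H\varphi(t)}}{h(2rD)^{d}}\geq2^{H\varphi(t)}r^{-3d^{2}}.
\end{equation}

Now we use the congruences. Since $\Delta$ is abelian,~\eqref{eq:Test} implies $\gamma^{n}\equiv\sigma_n(\gamma)\pmod{p}$ for all $\gamma\in\Gamma$. In particular, if $\gamma\equiv1$ modulo a prime $\mathfrak{p}$ above $p$, then $\gamma\equiv1$ modulo $\sigma_n^{-1}\mathfrak{p}$. The group $\langle\sigma_n\rangle$ has index at most $e$ in $\Delta$, so it has at most $e$ orbits on the primes above $p$. Reduction modulo one prime from each orbit embeds $\cG$ in a product of at most $e$ cyclic groups. The exponent $N$ of $\cG$ thus satisfies
\begin{equation}
\label{eq:Exponent}
N^{e}\geq|\cG|.
\end{equation}
On $\cG$, the automorphism $\vartheta$ acts as the $n^{e}$th power, and $\sigma_p$ acts as the $p$th power. From $\Phi_t(\vartheta)\Psi=0$ we get $N\mid\Phi_t(n^{e})$. Also, $\sigma_p^{e}=\vartheta^{j}$ for some $j\geq0$, and so $N\mid p^{e}-n^{ej}$. The result follows from~\eqref{eq:GLarge} and~\eqref{eq:Exponent}.
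\end{proof}

\section{Estimating a common multiple of $\gcd\left(\Phi_t(Y),X-Y^{j_t}\right)$}
\label{sec:Auxiliary}

Modulo the greatest common divisor in Proposition~\ref{prop:Lower}, the point $(p^{e},n^{e})$ behaves like a torsion point of order $t$. We now construct one small polynomial that vanishes at these torsion points for many $t$, but not at the point itself.

\begin{proposition}
\label{prop:Upper}
Let $X,Y\geq2$ be multiplicatively independent integers. Let $\cT$ be a finite nonempty set of odd positive integers, and let $j_t\geq0$ be an integer for each $t\in\cT$. Let $A$ and $B$ be positive integers with
\begin{equation}
\label{eq:AB}
AB\geq2\sum_{t\in\cT}t \quad\text{and}\quad \log X>8B^{2}\log(AB).
\end{equation}
Then there is an integer $Z\neq0$ that is divisible by $\gcd\left(\Phi_t(Y),X-Y^{j_t}\right)$ for every $t\in\cT$ and satisfies
\[
\log|Z|\leq6\left(A\log X+B\log Y\right).
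\]
\end{proposition}

\begin{proof}
Put $U\de AB\geq2$, and consider polynomials $F\in\Z[x,y]$ with $\deg_xF<A$ and $\deg_yF<B$. The conditions
\begin{equation}
\label{eq:Vanishing}
F\left(y^{j_t},y\right)\equiv0\pmod{y^{t}-1}, \quad t\in\cT,
\end{equation}
are at most $U/2$ linear equations in $U$ unknowns, with coefficients $0$ and $1$. By Siegel's lemma~\cite[Section~2.9]{BG}, there is a solution $F\neq0$ with coefficients of modulus at most $U$. By~\eqref{eq:Mahler}, the logarithmic Mahler measure of $F$, and of each of its divisors, is at most $2\log U$.

We are going to find $F^{*}\in\Z[x,y]$ such that
\begin{equation}
\label{eq:Fstar}
\begin{gathered}
\deg_xF^{*}<2A, \quad \deg_yF^{*}<2B, \quad \mm(F^{*})\leq2\log U, \\
F^{*}(X,Y)\neq0, \quad \Phi_t(y)\mid F^{*}\left(y^{j_t},y\right) \quad\text{for all } t\in\cT.
\end{gathered}
\end{equation}
If $F(X,Y)\neq0$, we take $F^{*}=F$. Otherwise, let $P\in\Z[x,y]$ be an irreducible factor of $F$ with $P(X,Y)=0$. A nonzero polynomial in $\Z[x]$ that vanishes at $X$ has logarithmic Mahler measure at least $\log X$. Hence~\eqref{eq:AB} implies that $a\de\deg_yP\geq1$.

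Let $G\in\Z[x,y]$ satisfy $P\nmid G$, $b\de\deg_yG<2B$ and $\mm(G)\leq2\log U$. We claim that $G(X,Y)\neq0$. Indeed, $\Res_y(P,G)$ is a nonzero element of $\Z[x]$. Express it through the differences of the roots in $y$, use $|\alpha-\alpha'|\leq2\max\{1,|\alpha|\}\max\{1,|\alpha'|\}$, and integrate the logarithm over $|x|=1$. This gives
\[
\mm\left(\Res_y(P,G)\right)\leq ab\log2+b\,\mm(P)+a\,\mm(G)\leq8B^{2}\log U<\log X.
\]
So the resultant does not vanish at $X$, which proves the claim.

Next, $P$ does not divide $P(x^{2},y^{2})$. If it did, then $P\bigl(X^{2^{i}},Y^{2^{i}}\bigr)=0$ for all $i\geq0$. This is impossible: distinct monomials take distinct values at $(X,Y)$, so one term dominates for large $i$.

Write $F=P^{\mu}F_1$ with $P\nmid F_1$, and define
\[
F^{*}(x,y)\de F_1(x,y)P\left(x^{2},y^{2}\right).
\]
The polynomials $P$ and $P(x^{2},y^{2})$ have the same Mahler measure. Thus the first line of~\eqref{eq:Fstar} holds, and the claim applies to both factors, giving $F^{*}(X,Y)\neq0$. Let $\zeta$ be a primitive $t$th root of unity, where $t\in\cT$. By~\eqref{eq:Vanishing}, either $F_1$ or $P$ vanishes at $(\zeta^{j_t},\zeta)$. In the second case $P$ also vanishes at $(\zeta^{2j_t},\zeta^{2})$, which is a conjugate point because $t$ is odd. This proves~\eqref{eq:Fstar}.

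Take $Z\de F^{*}(X,Y)$. Modulo $X-Y^{j_t}$ it is congruent to $F^{*}(Y^{j_t},Y)$, which is a multiple of $\Phi_t(Y)$. Finally,~\eqref{eq:Mahler} gives
\[
\log|Z|\leq2\log U+2A\log(2X)+2B\log(2Y)\leq6\left(A\log X+B\log Y\right). \qedhere
\]
\end{proof}

\section{Explicit computation of $\xi_q$}
\label{sec:Computing}

We return to the notation of Section~\ref{sec:Jacobi}. It would be too slow to evaluate $J_q$ term by term, or to exponentiate in $\Z[\zeta_r]/n$. The next result avoids both.

\begin{proposition}
\label{prop:Computing}
Assume that $n>(2r)^{e}$ and $Q\geq r^{2}$. Let $q,q'\leq Q$ be distinct primes congruent to $1$ modulo $r$, with $q\nmid n$. Given these data, one can either prove that $n$ is composite or verify~\eqref{eq:Test}, in time
\[
\Ot\left(dL^{2}+dr+\sqrt{rQ}+Q/r\right).
\]
\end{proposition}

\begin{proof}
We first compute $J_q$. There are only $s$ nonzero $r$th powers modulo $q$, so $g\de z^{s}$ has order $r$ for some positive integer $z\leq s+1$. We find it in time $\Ot(Q/r)$. A product of $s$ consecutive integers can be computed modulo $q$ in time $\Ot(\sqrt{s})$ by Strassen's method, which evaluates $(x+1)\cdots(x+\lfloor\sqrt{s}\rfloor)$ at $\lfloor\sqrt{s}\rfloor$ points. Hence all the factorials $(as)!$, $0\leq a<r$, and all the binomial coefficients in~\eqref{eq:Binomial}, are found modulo $q$ in time $\Ot(\sqrt{rQ})$.

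By definition, $J_q=\sum_{0\leq i<r}c_i\zeta_r^{i}$, where $c_i$ counts the $z$ with $\chi(z)\chi(1-z)=\zeta_r^{i}$. The polynomial $\sum_ic_ix^{i}$ takes the value $q-2$ at $1$, and~\eqref{eq:Binomial} gives its values modulo $q$ at $g,\ldots,g^{r-1}$. Since $0\leq c_i<q$, interpolation determines the integers $c_i$.

We now pass to $K$. Let $\eta$ be the trace of $\zeta_r$ to $K$. Its $d$ conjugates are distinct. For $\gamma\in\cO_K$ define
\[
f(x)\de\prod_{\rho\in\Delta}(x-\rho\eta), \qquad f_{\gamma}(x)\de\sum_{\rho\in\Delta}\rho(\gamma)\frac{f(x)}{x-\rho\eta}.
\]
Both polynomials lie in $\Z[x]$, and $f_{\gamma}(\eta)=\gamma f'(\eta)$. Put $W\de\lceil\sqrt{r}\log r\rceil$. By Lemma~\ref{lem:Stickelberger}, the number
\[
\gamma_q\de q^{W}\xi_q=q^{W-c}\,\Nm_{\Q(\zeta_r)/K}(J_q)^{2}
\]
lies in $\cO_K$. Its conjugates have modulus $q^{W}$, so for $\gamma\in\{\gamma_q,\sigma_n\gamma_q\}$ the coefficients of $f$ and $f_{\gamma}$ have modulus at most $dq^{W}r^{d}$. Let $M$ be the least power of $q'$ that exceeds twice this bound. Then $\log M=\Ot(d+\sqrt{r})$.

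Find an element of order $r$ modulo $q'$ as above, and lift it to a root of $\Phi_r$ modulo $M$. This defines a homomorphism $\Z[\zeta_r,1/q]\to\Z/M$. One multipoint evaluation gives the images of all $\sigma_a(J_q)$. Products and sums over cosets then give the images of all $\rho\gamma_q$ and $\rho\eta$, and a product tree gives $f$ and the two polynomials $f_{\gamma}$ modulo $M$. By the choice of $M$, we know them exactly. The cost is $\Ot(r\log M)=\Ot(dr+\sqrt{rQ})$.

Next we try to invert $f'$ in the ring $(\Z/n)[x]/(f)$, running the fast Euclidean algorithm as if $\Z/n$ were a field. This succeeds when $n$ is prime. Indeed, every prime of $K$ above $n$ then has norm at least $n^{t}>(2r)^{d}$, so it divides none of the differences $\eta-\rho\eta$ with $\rho\neq1$, and $f$ is separable modulo $n$. A failure therefore proves that $n$ is composite.

If the inversion succeeds, then the identity $f_{\gamma}(\eta)=\gamma f'(\eta)$ shows that $x\mapsto\eta$ maps $(\Z/n)[x]/(f)$ onto $\cO_K/n$. Both rings have $n^{d}$ elements, so this is an isomorphism, under which $f_{\gamma}/f'$ corresponds to $\gamma$. We can now check~\eqref{eq:Test} by repeated squaring in time $\Ot(dL^{2})$. If it fails, then $n$ is composite by~\eqref{eq:Frobenius}.
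\end{proof}

\section{Various sets of primes}
\label{sec:Primes}

From now on, $\beta\in(0,3/10]$ and $\delta\in(0,10^{-5}]$ are fixed, and $n$ is sufficiently large in terms of them. We also assume that $n$ has no prime factor up to $L^{2}$. The constants in exponents of the form $O(\delta)$ are absolute.

\subsection{The conductors}
By a \emph{supply of size $R$} we mean a pair $(e,\cR)$, where $e\leq R^{\delta}$ and $\cR$ is a set of at least $R^{1-2\delta}$ primes $r\in(\sqrt{R},R]$ such that:
\begin{enumerate}[(i)]
\item $r$ is $e$-regular and $P^{+}(r-1)\leq R^{\beta}$;
\item there are at least $R$ primes $q\leq R^{2+\delta}$ with $q\equiv1\pmod{r}$.
\end{enumerate}
The following lemma is the only place where~\eqref{eq:Admissible} is used.

\begin{lemma}
\label{lem:Supply}
In time $\Ot\left(R^{2+\delta}\right)$ one can find a supply of size $R$ or show that there is none. If $\beta$ is admissible, then a supply exists for all sufficiently large $R$.
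\end{lemma}

\begin{proof}
Put $Q\de R^{2+\delta}$. For the first statement, factor $r-1$ for every prime $r\leq R$, and list the primes among the at most $Q/r$ integers $1+ir\leq Q$ with $i\geq1$.

For an even integer $m$, let $e(m)$ be the quotient of $m$ by the product of the odd primes that divide it exactly once. Every odd prime $r$ is $e(r-1)$-regular. The number $e(m)$ is squarefull or twice a squarefull number, so only $O\left(R^{1-\delta/2}\right)$ integers $m\leq R$ have $e(m)>R^{\delta}$.

Every nonprincipal character to a prime modulus is primitive. Vaughan's mean value theorem~\cite[Chapter~28]{Davenport} therefore gives
\[
\sum_{r\leq R}\ \sum_{\substack{\chi\bmod r\\ \chi\neq\chi_0}}\Bigl|\sum_{m\leq Q}\Lambda(m)\chi(m)\Bigr|\ll\left(Q+Q^{5/6}R+Q^{1/2}R^{2}\right)\log^{4}Q\ll QR^{1-\delta/2}\log^{4}R.
\]
Hence, apart from $O\left(R^{1-\delta/2}\log^{4}R\right)$ primes $r$, the sum of $\Lambda(m)$ over $m\leq Q$ with $m\equiv1\pmod{r}$ is at least $Q/(2R)=R^{1+\delta}/2$. Higher prime powers contribute $O\left(R^{1+\delta/2}\right)$, and so (ii) holds for these $r$.

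After removing both exceptional sets and the primes up to $\sqrt{R}$, we still have $R^{1-o(1)}$ of the primes counted in~\eqref{eq:Admissible}. At least $R^{1-2\delta}$ of them share the same value of $e(r-1)$.
\end{proof}

\subsection{The degrees}
We cannot prescribe the order of $n$ modulo $r$. However, a variant of the usual count of primes with small order, as used in~\cite{AKS,LP}, controls the sum of the available degrees.

\begin{lemma}
\label{lem:Degrees}
Let $T\geq1$, $R\de TL^{1+7\delta}\leq L^{2}$ and $T'\de\max\{T,R^{\beta}\}$. Given a supply $(e,\cR)$ of size $R$, one can find in time $\Ot(RL)$ a set $\cT$ of positive integers $t\leq T'$, and for each of them a prime $r_t\in\cR$ with $t\mid\ord_{r_t}(n^{e})$, such that
\[
TL^{-5\delta}\leq\sum_{t\in\cT}t\leq2T'.
\]
\end{lemma}

\begin{proof}
Note that $e\leq L^{2\delta}$ and $|\cR|\geq RL^{-4\delta}$. Compute $t(r)\de\ord_r(n^{e})$ for all $r\in\cR$, and let $\cT^{*}$ be the set of all $t\leq T'$ that divide some $t(r)$. This takes time $\Ot(RL)$. It is enough to show that the elements of $\cT^{*}$ add up to at least $TL^{-5\delta}$, since we can then select them one by one until this bound is reached.

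Suppose that $t(r)\leq T$ for at least half of the primes $r\in\cR$. The primes with $t(r)=t$ divide $n^{et}-1$, so there are at most $etL$ of them. Thus
\[
\sum_{t\in\cT^{*}}t\geq\frac{|\cR|}{2eL}\geq\frac{TL^{\delta}}{2}.
\]

Otherwise, $t(r)>T$ for at least half of the primes. Every such $t(r)$ has a divisor in $[\sqrt{T},T']$. Indeed, we may take a prime factor that is at least $\sqrt{T}$ if there is one, and if not, we multiply prime factors together until the product first reaches $\sqrt{T}$. A given $t$ divides $r-1$ for at most $R/t$ primes $r\leq R$. Therefore,
\[
\sum_{t\in\cT^{*}}t\geq T\sum_{\substack{t\in\cT^{*}\\ t\geq\sqrt{T}}}\frac{1}{t}\geq\frac{T|\cR|}{2R}\geq\frac{TL^{-4\delta}}{2}.
\]
Both bounds exceed $TL^{-5\delta}$ for large $n$.
\end{proof}

\subsection{The prime factors of $n$}
We now exclude the integers that have only small prime factors. The first lemma adapts an argument of Lenstra~\cite{LenstraMiller}.

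\begin{lemma}
\label{lem:Fermat}
Suppose that $a^{n-1}\equiv1\pmod{n}$ for each of the first $\lceil2L\rceil$ primes $a$. If $p^{j}\mid n$, then $j\leq6\log L$.
\end{lemma}

\begin{proof}
We may assume that $j\geq1$. Let $i\de\lfloor\log_2p\rfloor+1$, so that $i\leq2L$ and $i\leq3\log p$. Since $p\nmid n-1$, each of the first $i$ primes satisfies $z^{p-1}\equiv1\pmod{p^{j}}$, and so do their $2^{i}>p$ squarefree products. This congruence has only $p-1$ solutions, so two of the products are congruent modulo $p^{j}$. The primes in question are less than $L^{2}$, whence $p^{j}\leq L^{2i}$.
\end{proof}

The second lemma is the main step of the deterministic Gauss sum test from~\cite{LenstraBourbaki}, see also~\cite[Section~4.4]{CP}. We arrange it so that all computations take place in $\Z[\zeta_{\ell}]/n$.

\begin{lemma}
\label{lem:Gauss}
Let $\ell$ be an odd prime, and let $\chi_1,\ldots,\chi_m$ be Dirichlet characters of order $\ell$ with prime conductors $r_i\leq L$. In time $\Ot\left(m\ell^{2}L^{2}\right)$ one can either prove that $n$ is composite, or prove that there are integers $a_i$ and $b(p)$ such that
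\begin{equation}
\label{eq:RankOne}
\chi_i(p)=\zeta_{\ell}^{a_ib(p)} \quad\text{for all } 1\leq i\leq m \text{ and all } p\mid n.
\end{equation}
\end{lemma}

\begin{proof}
Let $\tau_i\de\sum_{z}\chi_i(z)\zeta_{r_i}^{z}$. For every $p\mid n$, this Gauss sum is a unit modulo $p$, and applying the $p$th power map $\ell-1$ times gives
\begin{equation}
\label{eq:GaussSum}
\tau_i^{\,p^{\ell-1}-1}\equiv\chi_i(p)\pmod{p}.
\end{equation}
The number $\tau_i^{\ell}$ lies in $\Z[\zeta_{\ell}]$. It is $r_i$ times a product of $\ell-2$ Jacobi sums, see~\cite[Chapter~8]{IR}, so we can compute it modulo $n$ in time $\Ot(\ell^{2}L)$.

Write $n^{\ell-1}-1=\ell^{v}u$ with $\ell\nmid u$. Find the least $\nu\in[1,v]$ for which there are integers $c_i$ with
\[
\tau_i^{\,\ell^{\nu}u}\equiv\zeta_{\ell}^{c_i}\pmod{n} \quad\text{for all } i.
\]
For each $i$ this takes $O(\ell L)$ multiplications in $\Z[\zeta_{\ell}]/n$. If there is no such $\nu$, then $n$ is composite by~\eqref{eq:GaussSum}.

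If $\nu\geq2$, choose $i$ such that $\theta\de\tau_i^{\,\ell^{\nu-1}u}\in\Z[\zeta_{\ell}]$ is not congruent to a power of $\zeta_{\ell}$ modulo $n$. For each $0\leq j<\ell$, compute the greatest common divisor of $n$ and the coordinates of $\theta-\zeta_{\ell}^{j}$. None of these divisors is $n$, so either $n$ is composite or all of them are $1$. In the latter case, $\theta$ is not congruent to a power of $\zeta_{\ell}$ modulo any $p\mid n$. The order of $\tau_i$ in $\left(\Z[\zeta_{\ell},\zeta_{r_i}]/p\right)^{*}/\langle\zeta_{\ell}\rangle$ then divides $\ell^{\nu}u$ but not $\ell^{\nu-1}u$, and is thus a multiple of $\ell^{\nu}$. By~\eqref{eq:GaussSum}, we obtain $\ell^{\nu}\mid p^{\ell-1}-1$. For $\nu=1$ this holds by Fermat's theorem.

We may therefore write $p^{\ell-1}-1=\ell^{\nu}b(p)$. Raising~\eqref{eq:GaussSum} to the power $u$ gives $\chi_i(p)^{u}\equiv\zeta_{\ell}^{c_ib(p)}\pmod{p}$ for all $i$. The $\ell$th roots of unity are distinct modulo $p$, so this is an equality. As $\ell\nmid u$, it implies~\eqref{eq:RankOne}.
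\end{proof}

\begin{proposition}
\label{prop:LargeFactor}
Let $\lambda_0\de L^{0.501}$ and $R\de\lambda_0^{1/(1-\beta)}L^{10\delta}$. Given a supply $(e,\cR)$ of size $R$, one can, in time $L^{3+\beta/2+O(\delta)}$, either prove that $n$ is composite or prove that $n$ has a prime factor $p$ with $\log p\geq\lambda_0$.
\end{proposition}

\begin{proof}
Note that $R\leq L$ and $R^{\beta}\leq L^{1/4}$. First check the congruences in Lemma~\ref{lem:Fermat}, in time $\Ot(L^{3})$. For each $r\in\cR$ and each prime $\ell\mid(r-1)/e$, choose a character $\chi_{r,\ell}$ of order $\ell$ modulo $r$. For each $\ell$, apply Lemma~\ref{lem:Gauss} to all the chosen characters of that order. The total cost is $\Ot\left(R^{1+2\beta}L^{2}\right)$. This is within the stated bound, because
\[
0.501\cdot\frac{1+2\beta}{1-\beta}\leq1+\frac{\beta}{2} \quad\text{for}\quad 0\leq\beta\leq\frac{3}{10}.
\]
Indeed, the left-hand side is convex, and the inequality holds at both endpoints.

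Suppose that $n$ passes all these tests, and that $\log p<\lambda_0$ for every $p\mid n$. Let $b_{\ell}(p)$ be the integers from~\eqref{eq:RankOne}. By Lemma~\ref{lem:Fermat},
\[
\omega(n)\geq\frac{L^{0.499}}{6\log L}\geq m\de\left\lceil2R^{\beta}\right\rceil.
\]
Fix $m$ distinct prime factors of $n$. Since $2^{m}>\prod_{\ell\leq R^{\beta}}\ell$, there are two different subsets of them on which the sums of $b_{\ell}(p)$ agree modulo $\ell$, simultaneously for all $\ell$. Let $n_1\neq n_2$ be the products of the primes in these subsets. By~\eqref{eq:RankOne}, we have $\chi_{r,\ell}(n_1)=\chi_{r,\ell}(n_2)$ for all the chosen characters.

As $(r-1)/e$ is squarefree, $n_1/n_2$ is a perfect $((r-1)/e)$th power modulo $r$. Hence every $r\in\cR$ divides $n_1^{e}-n_2^{e}$, and
\[
R^{1-2\delta}\leq\sum_{r\in\cR}\log r\leq em\lambda_0\leq3R^{\beta+\delta}\lambda_0.
\]
This is false for large $n$, because $R^{1-\beta}\geq\lambda_0L^{7\delta}$ and $R^{3\delta}\leq L^{3\delta}$.
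\end{proof}

\section{Proofs of the results from Section~\ref{sec:Main}}
\label{sec:Proofs}

We begin by recording the inequality that comes from comparing the lower and the upper bound.

\begin{corollary}
\label{cor:Combined}
Let $p$ be a prime factor of $n$, and suppose that $n$ is not a power of $p$. Let $\cT$ be a finite nonempty set. Suppose that the hypotheses of Proposition~\ref{prop:Lower} hold for every $t\in\cT$, with some prime $r=r_t$ and with the same $e$, $H\geq1$ and $Q$. If $A$ and $B$ are positive integers such that $AB\geq2\sum_{t\in\cT}t$ and $\log p>8B^{2}\log(AB)$, then
\begin{equation}
\label{eq:Combined}
\sum_{t\in\cT}\left(H\varphi(t)\log2-4e^{2}t^{2}\log Q\right)\leq6e^{2}\left(A\log p+BL\right).
\end{equation}
\end{corollary}

\begin{proof}
The integers $X\de p^{e}$ and $Y\de n^{e}$ are multiplicatively independent. Let $N_t$ be the greatest common divisor from Proposition~\ref{prop:Lower}. Recall that $t$ is odd. If a prime $\ell$ divides $\Phi_t(Y)$, then either $\ord_{\ell}(Y)=t$, or $\ell\mid t$ and $\ell^{2}\nmid\Phi_t(Y)$. The numbers $N_t/\gcd(N_t,t)$ are therefore pairwise coprime, and their product divides the integer $Z$ from Proposition~\ref{prop:Upper}. Thus
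\[
\sum_{t\in\cT}\left(\log N_t-\log t\right)\leq6e\left(A\log p+BL\right).
\]
Now insert the lower bound for $\log N_t$, and use $t\leq r_t\leq Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
After increasing $\beta$ slightly if necessary, we may assume that it is rational. Fix a rational $\delta\in(0,10^{-5}]$ that is small in terms of $\varepsilon$. Integers $n$ below a constant depending on $\beta$ and $\delta$ are handled by the algorithm from~\cite{AKS}. We also switch to that algorithm if one of the supplies required below does not exist. By Lemma~\ref{lem:Supply}, this happens for only finitely many $n$.

Let $\lambda$ run through the numbers $2^{i}\lambda_0\leq L$ with $i\geq0$. For each of them, put
\[
k\de\frac{L}{\lambda}, \quad T\de kL^{17\delta}, \quad R\de kL^{1+24\delta}, \quad Q\de R^{2+\delta}, \quad T'\de\max\{T,R^{\beta}\}.
\]
Then $1\leq k\leq L^{0.499}$ and $R\leq L^{3/2}$. The algorithm is as follows.
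\begin{enumerate}
\item If $n$ is a perfect power, or has a prime factor up to $L^{2}$, declare it composite.
\item Find the supply required in Proposition~\ref{prop:LargeFactor}, and run the test given there.
\item For each $\lambda$, find a supply $(e,\cR)$ of size $R$, and find $\cT$ and the primes $r_t$ from Lemma~\ref{lem:Degrees}. Put
\[
S\de\sum_{t\in\cT}t, \qquad H\de\left\lceil L^{5\delta}\sqrt{L\lambda/S}\,\right\rceil.
\]
For each $t\in\cT$, take $H+1$ primes up to $Q$ that are congruent to $1$ modulo $r_t$. If one of them divides $n$, declare $n$ composite. Otherwise, call one of them $q'$, and apply Proposition~\ref{prop:Computing} to each of the other $H$.
\item If $n$ has not been shown to be composite, declare it prime.
\end{enumerate}

We first record the sizes of the parameters. We have $e\leq L^{2\delta}$, so $n>(2r_t)^{e}$. Lemma~\ref{lem:Degrees} gives
\begin{equation}
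\label{eq:SizeS}
kL^{12\delta}\leq S\leq2T'\leq2kL^{\beta+17\delta}.
\end{equation}
Also, $kT^{3}\leq L^{1.996+51\delta}$ and $kR^{3\beta}\leq L^{0.499+1.35}$. Hence $2k(T')^{3}\leq L^{2}$, which implies $L\lambda/S\geq(T')^{2}$. Together with~\eqref{eq:SizeS}, this yields
\begin{equation}
\label{eq:SizeH}
L^{5\delta}T'\leq H\leq\lambda L^{-\delta}+1.
\end{equation}
In particular $H+1\leq R$, so the primes needed in step (3) exist.

We now prove correctness. A prime $n$ passes every step. Suppose that a composite $n$ reaches step (4). By step (2), it has a prime factor $p$ with $\lambda\leq\log p<2\lambda$ for one of our values of $\lambda$. By step (1), it is not a power of $p$. We apply Corollary~\ref{cor:Combined} with
\[
A\de\left\lceil\sqrt{2Sk}\,\right\rceil\leq3\sqrt{Sk}, \qquad B\de\left\lceil\sqrt{2S/k}\,\right\rceil\leq3\sqrt{S/k}.
\]
The congruences~\eqref{eq:Test} were verified in step (3). Condition~\eqref{eq:Liouville} follows from~\eqref{eq:SizeH}, because $2^{\omega(t)}\log Q=L^{o(1)}$. Clearly $AB\geq2S$, and~\eqref{eq:SizeS} gives $8B^{2}\log(AB)\leq L^{1/3}<\log p$. Thus~\eqref{eq:Combined} holds.

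The right-hand side of~\eqref{eq:Combined} is at most
\[
6L^{4\delta}\left(6\lambda\sqrt{Sk}+3L\sqrt{S/k}\right)=54L^{4\delta}\sqrt{SL\lambda}.
\]
On the left-hand side, we have $\varphi(t)\geq tL^{-o(1)}$, while $e^{2}t^{2}\leq L^{-\delta}Ht$ by~\eqref{eq:SizeH}. So the left-hand side is at least
\[
HSL^{-o(1)}\geq L^{5\delta-o(1)}\sqrt{SL\lambda}.
\]
This is a contradiction for large $n$, and the algorithm is correct.

It remains to bound the running time. Step (1) takes time $\Ot(L^{3})$, and step (2) takes time $L^{3+\beta/2+O(\delta)}$. In step (3) there are $O(\log L)$ values of $\lambda$. Since $R\leq L^{3/2}$, the supply, the set $\cT$ and the primes $q$ are found in time $L^{3+O(\delta)}$. Since $\sqrt{R}<r_t\leq R$, one application of Proposition~\ref{prop:Computing} takes time
\[
L^{O(\delta)}\left(tL^{2}+(kL)^{3/2}\right).
\]
The elements of $\cT$ are distinct, so $|\cT|\leq\sqrt{2S}$. The total cost for one value of $\lambda$ is therefore at most
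\[
L^{O(\delta)}\sqrt{\frac{L\lambda}{S}}\left(SL^{2}+\sqrt{S}\,(kL)^{3/2}\right)=L^{O(\delta)}\left(L^{3}\sqrt{\frac{S}{k}}+kL^{5/2}\right).
\]
By~\eqref{eq:SizeS} and $k\leq L^{1/2}$, this is at most $L^{3+\beta/2+O(\delta)}$. The theorem follows from the choice of $\delta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:BH}]
By~\cite[Theorem~1]{BH}, there is a constant $C$ such that, for large $x$, at least $x/(\log x)^{C}$ primes $r\leq x$ satisfy $P^{+}(r-1)\leq x^{0.2961}$. Thus $\beta=0.2961$ is admissible, and $3+\beta/2=3.14805<3.149$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Cubic}]
By~\cite[Theorem~1.2]{OpenAI}, for every fixed $\beta\in(0,1/4)$ there are at least $x^{1-o(1)}$ primes $r\in(2x,5x]$ with $P^{+}(r-1)\leq x^{\beta}$. Replacing $x$ by $x/5$, we see that every such $\beta$ is admissible. Apply Theorem~\ref{thm:Main} with $\beta=\min\{\varepsilon,1/5\}$ and with $\varepsilon/2$ in place of $\varepsilon$.
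\end{proof}

\begin{thebibliography}{AKS04}

\bibitem[APR83]{APR}
L.~M. Adleman, C.~Pomerance, and R.~S. Rumely, \emph{On distinguishing prime numbers from composite numbers}, Ann. of Math. (2) \textbf{117} (1983), 173--206.

\bibitem[AKS04]{AKS}
M.~Agrawal, N.~Kayal, and N.~Saxena, \emph{PRIMES is in P}, Ann. of Math. (2) \textbf{160} (2004), 781--793.

\bibitem[BH98]{BH}
R.~C. Baker and G.~Harman, \emph{Shifted primes without large prime factors}, Acta Arith. \textbf{83} (1998), 331--361.

\bibitem[Ber07]{Bernstein}
D.~J. Bernstein, \emph{Proving primality in essentially quartic random time}, Math. Comp. \textbf{76} (2007), 389--403.

\bibitem[Ber05]{Berrizbeitia}
P.~Berrizbeitia, \emph{Sharpening ``PRIMES is in P'' for a large family of numbers}, Math. Comp. \textbf{74} (2005), 2043--2059.

\bibitem[BG06]{BG}
E.~Bombieri and W.~Gubler, \emph{Heights in Diophantine geometry}, Cambridge University Press, Cambridge, 2006.

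\bibitem[CP05]{CP}
R.~Crandall and C.~Pomerance, \emph{Prime numbers: a computational perspective}, 2nd ed., Springer, New York, 2005.

\bibitem[Dav00]{Davenport}
H.~Davenport, \emph{Multiplicative number theory}, 3rd ed., Springer, New York, 2000.

\bibitem[GG13]{GG}
J.~von~zur Gathen and J.~Gerhard, \emph{Modern computer algebra}, 3rd ed., Cambridge University Press, Cambridge, 2013.

\bibitem[IR90]{IR}
K.~Ireland and M.~Rosen, \emph{A classical introduction to modern number theory}, 2nd ed., Springer, New York, 1990.

\bibitem[KP97]{KP}
S.~Konyagin and C.~Pomerance, \emph{On primes recognizable in deterministic polynomial time}, The mathematics of Paul Erd\H{o}s, I, Springer, Berlin, 1997, pp.~176--198.

\bibitem[Len79]{LenstraMiller}
H.~W. Lenstra, Jr., \emph{Miller's primality test}, Inform. Process. Lett. \textbf{8} (1979), 86--88.

\bibitem[Len81]{LenstraBourbaki}
H.~W. Lenstra, Jr., \emph{Primality testing algorithms (after Adleman, Rumely and Williams)}, S\'eminaire Bourbaki 1980/81, Lecture Notes in Math., vol.~901, Springer, Berlin, 1981, pp.~243--257.

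\bibitem[LP19]{LP}
H.~W. Lenstra, Jr. and C.~Pomerance, \emph{Primality testing with Gaussian periods}, J. Eur. Math. Soc. \textbf{21} (2019), 1229--1269.

\bibitem[Lic22]{Lichtman}
J.~D. Lichtman, \emph{Primes in arithmetic progressions to large moduli and shifted primes without large prime factors}, preprint available at arXiv:2211.09641 (2022).

\bibitem[Mih07]{Mihailescu}
P.~Mih\u{a}ilescu, \emph{Dual elliptic primes and applications to cyclotomy primality proving}, preprint available at arXiv:0709.4113 (2007).

\bibitem[Mil76]{Miller}
G.~L. Miller, \emph{Riemann's hypothesis and tests for primality}, J. Comput. System Sci. \textbf{13} (1976), 300--317.

\bibitem[Mor07]{Morain}
F.~Morain, \emph{Implementing the asymptotically fast version of the elliptic curve primality proving algorithm}, Math. Comp. \textbf{76} (2007), 493--505.

\bibitem[Ope26]{OpenAI}
OpenAI, \emph{Weighted dilation graphs, smooth shifted primes and totient fibers}, preprint dated 24 September 2026, available at \url{https://github.com/openai/math}.

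\bibitem[QS26]{QinSun}
C.~Qin and X.~Sun, \emph{Deterministic primality testing in nearly cubic time under GRH}, preprint available at arXiv:2612.17054 (2026).

\bibitem[Shu26]{Shunia}
J.~M. Shunia, \emph{Deterministic polynomial-time primality testing with a single binomial congruence}, preprint available at arXiv:2611.02280 (2026).

\bibitem[Was97]{Washington}
L.~C. Washington, \emph{Introduction to cyclotomic fields}, 2nd ed., Springer, New York, 1997.

\end{thebibliography}

\end{document}
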